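# The phase diagram of the O(n) loop model on planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since the late 1980s, the O(n) loop model on random triangulations has been expected to have three critical phases, called generic, dilute and dense. This prediction comes from an explicit solution of a boundary value problem, which is assumed to be the solution that counts maps.

We prove the prediction for $0<n<2$, allowing a bending energy and arbitrary weights on empty faces of bounded degree. We obtain exact asymptotics in each phase. We show that the transition is unique, and determine its order and the bending weights for which it occurs. The proof combines a differential system with nonnegative coefficients with a residue computation reminiscent of Tutte's invariants.

## 1. Introduction

Take a rooted planar map with root face of degree $\ell$, and draw on its dual disjoint simple loops that avoid the root face. We require every face crossed by a loop to be a triangle. The other non-root faces are *empty*, and have degree between $3$ and a fixed bound $d$. We give a weight $u$ to each vertex, $n$ to each loop, $h$ to each crossed triangle and $g_k\ge0$ to each empty face of degree $k$. A *bending weight* $\alpha$ is added whenever a loop turns the same way in two consecutive triangles.

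Let $F_\ell(u)$ be the total weight of these configurations, with $F_0=u$, and let $u_c$ be its radius of convergence. Throughout, $h,\alpha>0$ and
$$n=2\cos\pi b,\qquad 0<b<1/2 .$$
The model is *fully packed* if $g=0$. Up to positive constants, the predicted behaviours are as follows.

| Phase | $[u^N]F_\ell$ as $N\to\infty$ | $F_\ell(u_c)$ as $\ell\to\infty$ |
|---|---|---|
| generic | $u_c^{-N}N^{-5/2}$ | $\gamma^\ell\,\ell^{-5/2}$ |
| dilute | $u_c^{-N}N^{-2-b}$ | $\gamma^\ell\,\ell^{-2-b}$ |
| dense | $u_c^{-N}N^{-2-b/(1-b)}$ | $\gamma^\ell\,\ell^{-2+b}$ |

*Table 1. The three phases.*

This picture comes from matrix integrals [Ko89, GK89, EZ92, EK95]. Borot, Bouttier and Guitter derived the functional equation combinatorially, introduced the bending weight, and computed the expected critical lines [BBG12a, BBG12b, BBG12c]. Borot, Bouttier and Duplantier then studied large triangulations at non-generic critical points [BBD23].

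The difficulty is to prove which weights belong to which phase. Budd and Chen did this for a rigid model on quadrangulations [Bu18], and Korzhenkova extended part of their approach to triangles [Kor22]. The case $n=1$, $\alpha=1$ is the Ising model, which has its own methods [BK87, BBM11]. Recently, Berestycki and Da Silva settled the fully packed case with $\alpha=1$. They point out that the phase diagram is otherwise established only in the rigid case [BDS25].

Bernardi, Bousquet-Mélou and Raschel [BBR16] solved boundary value problems for quadrant walks by adapting an idea of Tutte [Tu95]. They subtract a *decoupling function*, obtain an *invariant*, and identify it from its poles. Section 3 has a similar structure, and we borrow their terminology. Our results are as follows.

- Every model lies in one of the three phases, and has the asymptotics of Table 1 (Theorem 11).
- There is an explicit number $\alpha_c(n)$ with the following property, for any $g\neq0$. If $\alpha\ge\alpha_c(n)$, the model is always generic. Otherwise it is generic for $h<h_c$, dilute for $h=h_c$ and dense for $h>h_c$, and the transition has order $1/b$ (Theorem 15). For triangulations with $\alpha=1$,
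$$g_3/h_c=1+\sqrt{(2-n)/(6+n)} .$$

The exponents, this value of $h_c$ and the existence of $\alpha_c$ were predicted in the works above. Our contribution is their proof, for all face weights of bounded degree.

We now collect the basic tools. Euler's relation gives
$$F_\ell(u;g,h)=\lambda^{\ell+2}F_\ell\big(u/\lambda^2;(\lambda^{k-2}g_k)_k,\lambda h\big).\tag{1}$$
Hence **we take $h=1/(1+\alpha)$** until Theorem 15. Set
$$c=\frac{\alpha-1}{\alpha+1},\qquad \xi(x)=\frac{1-x}{1-cx},\qquad \iota(x)=\xi(-\xi(x)).$$
The map $\xi$ is an involution, and sends the unit disc into the right half-plane.

By the gasket decomposition [BBG12b], $F_\ell$ counts maps without loops, with a weight $u$ per vertex and $G_k$ per non-root face of degree $k$, where
$$U(x):=\sum_{k\ge1}G_kx^{k-1}=\sum_kg_kx^{k-1}+n\sum_{k\ge1,\,k'\ge0}A_{k,k'}x^{k-1}F_{k'} .\tag{2}$$
The numbers $A_{k,k'}\ge0$ count rings of triangles, and
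$$\sum A_{k,k'}x^{k-1}y^{k'}=-\partial_x\log\big((1-cx)(\xi(x)+\xi(y))\big)=\frac1{\iota(y)-x}.$$
This series converges absolutely when $|x|,|y|\le1$ and $|xy|<1$. Also $A_{k,0}>0$, so $G_k>0$ for $u>0$.

Maps without loops are counted as follows [BG12; Ey16, Ch. 3]. Write $Y=t+S+R/t$, where $R,S$ are the series in $u$ without constant term defined by
$$S=[t^0]U(Y),\qquad R=u+[t^{-1}]U(Y).\tag{3}$$
Their coefficients are nonnegative. Let $\gamma_\pm=S\pm2\sqrt R$ and $m_j=[t^0]Y^j$. Then
$$W(x):=\sum_{\ell\ge0}\frac{F_\ell}{x^{\ell+1}}=\frac12\Big(x-U(x)-M(x)\sqrt{(x-\gamma_-)(x-\gamma_+)}\Big),\tag{4}$$
$$M(x)=1-\sum_{k\ge2}G_k\sum_{j=0}^{k-2}m_jx^{k-2-j}.$$
Moreover, if $u$ and the $G_k$ are treated as independent variables,
$$\partial_uF_\ell=m_\ell,\qquad k\,\partial_{G_k}F_\ell=C_{\ell,k}:=\sum_{j\ge1}j\,[t^j]Y^\ell\,[t^{-j}]Y^k.\tag{5}$$

**Notation.** A dot denotes the total derivative in $u$. We write $I=[\gamma_-,\gamma_+]$ and $V(x)=x^2/2-\sum g_kx^k/k$. The boundary values of a function $f$ on a real cut are $f^+$ and $f^-$.

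## 2. A positive system and the generic phase

By (2) and (5), the sequence $\dot F=(\dot F_\ell)$ satisfies $\dot F=m+n\mathcal T\dot F$, where
$$(\mathcal Tf)_\ell=\sum_{k,k'}\frac1k\,C_{\ell,k}A_{k,k'}f_{k'}.$$
Thus $\dot F_\ell=\Omega_\ell(R,S)$, with $\Omega=\sum_{i\ge0}(n\mathcal T)^im$. Each $\Omega_\ell$ is a power series in two independent variables $R,S$, with nonnegative coefficients. Let $\mathcal D=\{|S|+2\sqrt{|R|}<1\}$.

**Lemma 1.** *The series $\Omega_\ell$ converge absolutely on $\mathcal D$, and $|\Omega_\ell|\le\frac{2+n}{2-n}\big(|S|+2\sqrt{|R|}\big)^\ell$.*

*Proof.* We may assume $R,S>0$. The $m_\ell$ are the moments of the arcsine law $\nu_0$ on $I$. For $y\in I$, write $\iota(y)=\tau+S+R/\tau$ with $|\tau|<\sqrt R$. Then $[t^{-j}]\log(1-Y/\iota(y))=-\tau^j/j$, so that
$$m_\ell+2\sum_k\frac1k\,C_{\ell,k}\,\iota(y)^{-k}=m_\ell+2\sum_{j\ge1}\tau^j\,[t^j]Y^\ell .$$
By Poisson's formula, this is the $\ell$-th moment of the harmonic measure of $I$ seen from $\iota(y)$. These probability measures define a Markov kernel $\mathcal B$ on $I$.

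Hence, if $f$ is the moment sequence of a signed measure $\nu$ on $I$, then $2\mathcal Tf$ is that of $\mathcal B\nu-\nu(I)\nu_0$. For $i\ge1$, it follows that $(n\mathcal T)^im$ comes from a measure of mass $0$ and total variation at most $2(n/2)^i$. Summing over $i$ gives the bound. ∎

The chain $\mathcal B$ is reminiscent of the ricocheted random walk of [Bu18].

Let $\mathcal W$ be the Banach space of power series in $x$ with absolutely summable coefficients. By Lemma 1, $\mathcal U=n\sum A_{k,k'}x^{k-1}\Omega_{k'}(R,S)$ is a holomorphic map from $\mathcal D$ to $\mathcal W$. Put $a_j=[t^j]U'(Y)$. Differentiating (2) and (3) gives an autonomous system on $\mathcal D\times\mathcal W$:
$$\dot U=\mathcal U,\qquad\begin{pmatrix}1-a_0&-a_1\\-Ra_1&1-a_0\end{pmatrix}\binom{\dot S}{\dot R}=\binom{[t^0]\,\mathcal U(Y)}{1+[t^{-1}]\,\mathcal U(Y)}.\tag{6}$$
Since $1-M(x)=\int\frac{U(x)-U(y)}{x-y}\,d\nu_0(y)$, an integration by parts gives $M(\gamma_\pm)=1-a_0\mp\sqrt R\,a_1$. The determinant in (6) is therefore $M(\gamma_+)M(\gamma_-)$. It equals $1$ at $u=0$.

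We now define $u_c$ as the maximal time for which the solution exists, with $(R,S)\in\mathcal D$ and nonzero determinant. It will turn out to be the radius of convergence of every $F_\ell$, $\ell\ge1$. By Pringsheim's theorem, the series $R$, $S$ and $U(1)$ converge on $[0,u_c)$, and they increase there. As $u\le R<1$, the time $u_c$ is finite.

**Definition 2.** The model is *generic* if $\gamma_+(u_c)<1$, and *non-generic* if $\gamma_+(u_c)=1$.

In the generic case $\dot U$ is bounded, so $U$ has a limit in $\mathcal W$ at $u_c$. Maximality then forces $M(\gamma_+)=0$ at $u_c$.

**Lemma 3.** *For $0<u\le u_c$ we have $|\gamma_-|<\gamma_+$. The function $W$ is bounded, and is the Stieltjes transform of the density*
$$\rho(x)=\frac1{2\pi}M(x)\sqrt{(\gamma_+-x)(x-\gamma_-)}$$
*on $I$, of mass $u$. On $I$,*
$$W^++W^-=x-U(x),\qquad M(x)\ge G_3(\gamma_+-x).\tag{7}$$
*If the model is non-generic, then $\sum g_k<1$.*

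*Proof.* The first claim follows from $R,S>0$. For $u<u_c$, Lemma 1 shows that (4) converges for $\gamma_+<|x|<1$. This gives the density and the boundary equation. The inequality follows termwise from $M(\gamma_+)\ge0$ and $|x|\le\gamma_+$.

By monotone convergence, $M(\gamma_+)\ge0$ also holds at $u_c$. Hence $\sum_{k\ge2}G_k\gamma_+^{k-2}\le1$, which gives the last claim. It also shows that $U$ and $M$ converge absolutely on $|x|\le\gamma_+$, with $|M|\le2$. So the formulas pass to the limit $u=u_c$. Finally, $W$ is bounded by (4) for $|x|\le\gamma_+$, and by $W(\gamma_+)<\infty$ for $|x|\ge\gamma_+$. ∎

**Lemma 4.** *Each $F_\ell$ extends holomorphically to every point $u'\ne u_c$ of the circle $|u|=u_c$.*

*Proof.* The coefficients of $u$ and $u^2$ in $R$ are positive, so $|R(u')|<R(u_c)$. Hence $(R,S)(u')\in\mathcal D$, and $U$ has a radial limit in $\mathcal W$ at $u'$. The series $a_0,a_1$ have nonnegative coefficients in $u$. Therefore
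$$|1-a_0(u')|\ge1-a_0(u_c)\ge\sqrt{R(u_c)}\,a_1(u_c)>\sqrt{|R(u')|}\,|a_1(u')|.$$
So (6) is regular at the limit point, and Cauchy's theorem extends its solution. ∎

**Proposition 5.** *A generic model has the asymptotics of the first line of Table 1. Genericity is an open condition on $(g,c)$, and $u_c$ is analytic in $g$ in this phase.*

*Proof.* Multiply the vector field (6) by its determinant, and call $s$ the new time. At the limit point, $1-a_0=\sqrt R\,a_1>0$, so the adjugate matrix has positive entries. At this point we thus have
$$dR/ds>0,\qquad dS/ds>0,\qquad dU/ds=0 .$$
Hence $dM(\gamma_+)/ds<0$, while $M(\gamma_-)>0$. The orbit crosses the hypersurface $M(\gamma_+)=0$ transversally. This gives openness and analyticity.

It also shows that $du/ds$ has a simple zero. So $R$ and $S$ are holomorphic in $\sqrt{u_c-u}$, with negative linear terms. The same holds for $\dot F_\ell=\Omega_\ell(R,S)$, since $\Omega_\ell$ is nonconstant with nonnegative coefficients. Lemma 4 and singularity analysis [FS09, Ch. VI] give the exponent $5/2$ in $N$.

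At $u_c$, the density is equivalent to a positive multiple of $(\gamma_+-x)^{3/2}$. Laplace's method applied to $F_\ell=\int x^\ell\rho$ gives the exponent in $\ell$. ∎

**Example: the fully packed model with $\alpha=1$.** Here $U(x)=nW(2-x)$. Suppose the model is generic, and take $u=u_c$. On $(\gamma_+,1)$, the function $x-2W(x)-nW(2-x)$ has derivative larger than $1$, because $-W'$ is positive and decreasing. But by (4) and $M(\gamma_+)=0$, this derivative tends to $0$ at $\gamma_+$. So the model is non-generic.

## 3. An invariant method for loops

### 3.1 Decoupling and dual invariants

We now use $\xi$ as a coordinate. The cut $I$ becomes $[\varepsilon,L]$, with $\varepsilon=\xi(\gamma_+)\ge0$. Let
$$\widetilde W(\xi)=\int_I\frac{\rho(y)\,dy}{\xi-\xi(y)},\qquad\widetilde V(\xi)=V(x(\xi))+(2-n)\,u\log(1-c\xi).$$
By (2) and (7), the function
$$2\int\log|x-y|\,\rho(y)\,dy-n\int\log\big((1-cx)(\xi(x)+\xi(y))\big)\rho(y)\,dy-V(x)$$
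is constant on $I$. Changing variables and differentiating gives
$$\widetilde W^++\widetilde W^-+n\widetilde W(-\xi)=\widetilde V'(\xi).$$

The right-hand side is removed by the rational *decoupling function*
$$D(\xi)=\frac{2\widetilde V'(\xi)-n\widetilde V'(-\xi)}{4-n^2}.$$
Indeed, $w=\widetilde W-D$ satisfies
$$w^++w^-+n\,w(-\xi)=0 .\tag{8}$$
An invariant in the sense of [BBR16] would have equal boundary values. We shall get one by pairing $w$ with solutions of the equation with opposite sign.

We write these solutions in the elliptic parametrization of [EK95, BBG12b]:
$$\xi=-K\sum_{m\in\mathbb Z}\frac1{\cos(z+2imT)}=-K\Big(\frac1C+4pC+O(p^2)\Big),\qquad C=\cos z,\quad p=e^{-2T}.\tag{9}$$
For a unique pair $K,T>0$, this Jacobi function maps the strip $|\Re z|<\pi$, modulo $z\mapsto-z$ and $z\mapsto z+2iT$, conformally onto the sphere minus $[\varepsilon,L]$. It sends $\pi$ to $L$ and $\pi+iT$ to $\varepsilon$, and it changes sign under $z\mapsto z+\pi$.

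When $\varepsilon=0$, we have $T=\infty$, $K=L$ and $\xi=-L/C$. In this case
$$C=C_\infty+\frac{L(1-c)}{x-1},\qquad C_\infty=-cL>-1.\tag{10}$$
A subscript $\infty$ always refers to the point $x=\infty$.

**Definition 6.** A *dual invariant* is an even meromorphic function $\phi(z)$ such that:

- $\phi(z+\pi)+\phi(z-\pi)=n\phi(z)$;
- $\phi$ has period $2iT$, or at most exponential growth in $\Im z$ if $T=\infty$;
- the poles of $\phi$ in $|\Re z|\le\pi$ lie above $\varepsilon$ or $L$.

As a function of $\xi$, it is holomorphic off the cut and satisfies $\phi^++\phi^-=n\,\phi(-\xi)$.

For $T=\infty$, examples are $\cos jz$ with $j\in\pm b+2\mathbb Z$, and in particular
$$\theta=\cos bz,\qquad\text{as well as}\qquad\eta=\frac{\sin(1-b)z}{\sin z}.$$
The operator $C\partial_C$ preserves dual invariants. With primes denoting derivatives in $C$,
$$C\theta'=b(\theta-\eta),\qquad\cos(2-b)z=\theta-2(1-C^2)\eta .\tag{11}$$

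For $T<\infty$, let
$$\chi(z)=\sum_{m\in\mathbb Z}\frac{e^{i(b-1)(z+2imT)}}{\sin(z+2imT)} .$$
This function has period $2iT$ and satisfies $\chi(z+\pi)=e^{i\pi b}\chi(z)$. Let $j$ run over $b,2-b,2+b,4-b,\dots$, and let $e_j=\pm1$ according as $j\equiv\pm b \pmod 2$. Summing geometric series gives two dual invariants:
$$\phi_-=\frac i2\big(\chi(z)+\chi(-z)\big)=\eta+2\sum_je_j\frac{p^j}{1-p^j}\cos jz,$$
$$\phi_+=\frac{i(1-p^b)}{4p^{b/2}}\big(\chi(iT+z)+\chi(iT-z)\big)=\sum_je_j\frac{(1-p^b)\,p^{(j-b)/2}}{1-p^j}\cos jz .\tag{12}$$
Their poles at $z=0$ and $z=iT$ cancel. They only have simple poles, above $L$ and $\varepsilon$ respectively.

### 3.2 The invariant lemma

We first describe $w$ when the cut reaches $0$.

**Lemma 7.** *Let the model be non-generic, and $u=u_c$. Near $\xi=0$ we have $w=\sum_jA_j(-\xi)^j$, where $j$ runs over $1\pm b,\,3\pm b,\dots$ Moreover, either $A_{1-b}>0$, or $A_{1-b}=0>A_{1+b}$.*

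*Proof.* By (8), the function $f(s)=w(-e^s)$ extends to a left half-plane, where it satisfies $f(s+i\pi)+nf(s)+f(s-i\pi)=0$. So $f=f_++f_-$, where $f_\pm$ are linear combinations of $f(s)$ and $f(s+i\pi)$, and $e^{-(1\pm b)s}f_\pm(s)$ has period $i\pi$. Expand these periodic functions as Laurent series in $\xi^2$. Since $w$ is bounded near $0$, only positive exponents $j$ occur.

The density of $\widetilde W$ is then
$$\frac{\sin\pi b}\pi\big(A_{1-b}\,\xi^{1-b}-A_{1+b}\,\xi^{1+b}\big)+O(\xi^{3-b}).\tag{13}$$
By (7), it is at least a positive multiple of $\xi^{3/2}$. The alternative follows, since $3-b>3/2$. ∎

We call the model *dense* in the first case and *dilute* in the second. The same argument expands a dual invariant as $\sum_i\phi_i(-\xi)^i$, with $i\in\pm b+2\mathbb Z$ bounded below.

For $\phi$ holomorphic at $x=\infty$, define
$$\mathcal L(\phi)=[x^{-1}]\big(V'(x)\phi\big)-(2-n)\,u\,\phi_\infty .$$

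**Lemma 8 (invariant lemma).** *Let $0<u\le u_c$, and let $\phi$ be a dual invariant. Then $\mathcal L(\phi)=r_L+r_\varepsilon$, where:*

- *for an endpoint $e\ne0$, we have $r_e=0$ if $\phi$ has at most a simple pole in $z$ above $e$;*
- *$r_L\ne0$ if $\phi$ has a triple pole above $L$;*
- *if $\varepsilon=0$, then $r_0=2\sin^2(\pi b)\sum_jA_j\,\phi_{-1-j}$.*

*Proof.* Let a bar denote the substitution $\xi\mapsto-\xi$. The functions $w^\circ=w+\frac n2\bar w$ and $\phi^\circ=\phi-\frac n2\bar\phi$ change sign across the cut. Consider
$$B=w\phi-\bar w\bar\phi+\frac n2(\bar w\phi-w\bar\phi)=w^\circ\phi^\circ-\Big(1-\frac{n^2}4\Big)\bar w\bar\phi .$$
The second expression shows that $B$ has equal boundary values on the cut: it is an invariant. The first shows that $B$ is odd, so it has no jump on $[-L,-\varepsilon]$ either. Its growth at the endpoints is polynomial. Hence $B$ is rational.

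We now sum the residues of $B\,d\xi$. Replacing $w$ by $\widetilde W-D$ splits $B$ into two parts.

- The part containing $D$ is $-\frac12\big(\widetilde V'\phi-\overline{\widetilde V'\phi}\big)$. The poles of $\widetilde V'd\xi$ and their mirror images contribute
$$[x^{-1}](V'\phi)+(2-n)u\,\big(\phi|_{\xi=\infty}-\phi_\infty\big).$$
- The part containing $\widetilde W$ has residue $-(2-n)u\,\phi|_{\xi=\infty}$ at $\xi=\infty$.

These contributions add up to $\mathcal L(\phi)$.

Each pair $\pm e$ of nonzero endpoints contributes $-r_e:=2\operatorname{Res}_e w^\circ\phi^\circ$. If a pole of $\widetilde V'(-\xi)$ lies on the cut, its contribution is still the one counted above. Now $w^\circ$ is a holomorphic multiple of $\sqrt{\xi-e}$, and the multiplier is nonzero at $L$ by (7). This proves the first two claims.

Finally, for $w=(-\xi)^j$ and $\phi=(-\xi)^i$ we have $B=-(\sin\pi i\,\sin\pi j+\sin^2\pi b)\,\xi^{i+j}$. Taking $i+j=-1$ gives $r_0=-\operatorname{Res}_0B$ as stated. ∎

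The function $B$ is a bilinear version of the classical quadratic relation of the O(n) model [Ko89, EZ92].

Two consequences will be used. For $u<u_c$,
$$\mathcal L(\phi_+)=\mathcal L(\phi_-)=0 .\tag{14}$$
At a non-generic point, $\mathcal L(\theta)=\mathcal L(\eta)=0$ and
$$\mathcal L\big(\cos(2\pm b)z\big)=\sin^2(\pi b)\,(2L)^{2\pm b}A_{1\pm b}.\tag{15}$$

## 4. Dense and dilute exponents

Fix a non-generic model. As $u\uparrow u_c$, we have $p\to0$ and $K\to L$. Expansions in this limit appear in [BBD23]; the invariant lemma gives us the signs of their coefficients.

Put $X=p^{1-b}$ and $Z=p^b$, so that $p=XZ$. By (9) and (12), the functions $\mathcal L(\phi_\pm)$ are holomorphic in $(u,K,X,Z,g,c)$ near the limit point, with $X$ and $Z$ regarded as independent.

**Proposition 9.** *Near this point, the solutions of (14) are given by holomorphic functions of $(X,Z,g,c)$ of the form*
$$u=u_0-X\big(a+a'Z+O(Z^2)+O(X)\big),\qquad K=K_0+O(X),\tag{16}$$
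*where $u_0,K_0,a,a'$ depend only on $(g,c)$. At $u=u_0$, $K=K_0$, $p=0$, we have*
$$(2-n)\,\theta_\infty\,a=\mathcal L\big(\cos(2-b)z\big).\tag{17}$$
*For the fixed model, $a>0$ if it is dense, and $a=0<a'$ if it is dilute.*

*Proof.* At $X=0$ we have $\phi_+=\theta$ and $\phi_-=\eta+\frac{2Z}{1-Z}\theta$. The system then reduces to $\mathcal L(\theta)=\mathcal L(\eta)=0$, which does not involve $Z$. At fixed $\xi$, we have $K\partial_K=C\partial_C$. The Jacobian in $(u,K)$ is triangular and invertible:

- $\partial_u\mathcal L(\theta)=-(2-n)\theta_\infty<0$, since $z_\infty$ is imaginary or lies in $[0,\pi)$;
- $K\partial_K\mathcal L(\theta)=\mathcal L(C\theta')=0$, by (11);
- $K\partial_K\mathcal L(\eta)=\mathcal L(C\eta')\ne0$, by Lemma 8, since $C\eta'$ is bounded at $\xi=0$ and has a triple pole above $L$.

The implicit function theorem gives (16).

By (9), $\partial_pC=4C^3$ at $p=0$ and fixed $\xi$. Moreover,
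$$4C^3\theta'=4C\theta'-b\cos(2-b)z+b\cos(2+b)z .$$
Write $\mathcal A_\pm=\mathcal L(\cos(2\pm b)z)$. At $X=0$, formula (12) gives
$$(2-n)\,\theta_\infty\,\partial_Xu=\partial_X\mathcal L(\phi_+)=(1-Z)(Z\mathcal A_+-\mathcal A_-)+bZ(\mathcal A_+-\mathcal A_-).$$
This proves (17). If $\mathcal A_-=0$, it also gives $(2-n)\theta_\infty a'=-(1+b)\mathcal A_+$. The signs follow from (15) and Lemma 7. ∎

We shall need the jumps of the functions $\cos jz$ when $T=\infty$. Parametrize $I$ by $\xi=L/\cosh\varphi$, so that $\varphi\ge0$ increases with $x$. Then
$$-\frac1\pi\,\Im\,(\cos jz)(x+i0)=\frac{\sin\pi j}\pi\,\sinh j\varphi .\tag{18}$$

**Lemma 10.** *For $\ell\ge1$, the derivative $\dot F_\ell$ is a holomorphic function of $(K,X,Z)$ near $(L,0,0)$. Its derivative in $Z$ at this point is negative.*

*Proof.* Let
$$\Xi(z)=\chi(z)-\chi(-z)=\frac{2\cos(1-b)z}{\sin z}+4\sum_j\frac{p^j}{1-p^j}\sin jz .$$
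This function has residue $2$ at $0$ and residue $n$ at $\pm\pi$. We claim that, for $u<u_c$,
$$\dot w\,d\xi=-\frac{\Xi(z-z_\infty)+\Xi(z+z_\infty)}{2+n}\,dz.\tag{19}$$

Both sides have the form $G(z)\,dz$, where $G$ has period $2iT$ and satisfies $G(z+\pi)+G(z-\pi)=nG(z)$. For the left-hand side this follows from (8). The endpoints create no poles, since the derivative of $\widetilde W$ in $u$ has at most inverse square root singularities. This derivative is equivalent to $1/\xi$ at infinity, and
$$\dot D=\frac1{2+n}\Big(\frac2{\xi-1/c}+\frac n{\xi+1/c}\Big),$$
which is read as $0$ if $c=0$. So both sides of (19) have the same simple poles and residues in $|\Re z|\le\pi$.

Their difference is therefore entire. Its Fourier coefficients vanish, because $2\cosh(\pi^2m/T)\ne n$ for every integer $m$. This proves (19).

Now $\dot W\,dx$ differs from $\dot w\,d\xi$ by a fixed rational form. The right-hand side of (19) is even in $z_\infty$, hence holomorphic in $\cos z_\infty$. Extracting $[x^{-\ell-1}]$ by a contour integral proves the first claim.

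The coefficient of $Z$ in (19), at $X=0$, is $\frac{8\theta_\infty}{(2+n)b}\,d\theta$. By (18), the required derivative is thus a negative multiple of
$$[x^{-\ell}]\,\theta=\frac{\sin\pi b}\pi\int_{\gamma_-}^1x^{\ell-1}\sinh(b\varphi)\,dx .$$
This integral is positive, because $\gamma_->-1$ and $\sinh b\varphi$ increases with $x$. ∎

**Theorem 11.** *Every model is generic, dilute or dense. For each $\ell\ge1$, the coefficient $[u^N]F_\ell$ is equivalent to a positive constant times the corresponding entry of Table 1. The same holds for $F_\ell(u_c)$ as $\ell\to\infty$, with $\gamma=\gamma_+(u_c)$.*

*Proof.* Proposition 5 covers the generic case. In the other cases, the estimate in $\ell$ follows from (13) by Laplace's method. For the estimate in $N$, let $v=u_c-u$.

In the dense case, (16) reads $v=XQ(X,Z)$, with $Q$ holomorphic and $Q(0,0)>0$. Put $\delta=b/(1-b)$. Then
$$X=v\,Q^{-1},\qquad Z=v^\delta Q^{-\delta}.$$
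By the implicit function theorem, $X$ and $Z$ are holomorphic functions of $(v,v^\delta)$.

In the dilute case, put $X'=p^{1-2b}$, so that $X=X'Z$. Then (16) reads $v=p\,Q(X',Z)$, with $Q(0,0)=a'>0$. Put $\delta=b$. Then
$$Z=v^bQ^{-b},\qquad X'=v^{1-2b}Q^{2b-1},$$
and $X'$ and $Z$ are holomorphic functions of $(v^b,v^{1-2b})$.

In both cases the solution extends to a disc around $u_c$ slit along $[u_c,\infty)$. There $Z$ is equivalent to a positive multiple of $v^\delta$, and $X=o(Z)$. By Lemma 10,
$$\dot F_\ell=\dot F_\ell(u_c)-\kappa_\ell\,v^\delta\,(1+o(1)),\qquad\kappa_\ell>0 .$$
Since $0<\delta<1$, Lemma 4 and singularity analysis give the exponent $2+\delta$. ∎

## 5. The phase diagram

We first show that the number $a$ decides the phase locally.

**Proposition 12.** *Near a non-generic model, the model with parameters $(g,c)$ is dense if $a>0$, dilute if $a=0$, and generic if $a<0$. In the first two cases $u_c=u_0$. As $(g,c)$ tends to a dilute point with $a<0$, the difference $u_c-u_0$ is equivalent to a positive multiple of $|a|^{1/b}$.*

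*Proof.* On the branch (16), with $X=p^{1-b}$ and $Z=p^b$,
$$\frac{du}{dp}=-p^{-b}\beta(p),\qquad\beta(p)=(1-b)a+a'p^b+o(p^b),$$
uniformly in $(g,c)$. Choose a small value $p_0$ reached by the fixed model at some $u<u_c$. By continuous dependence in (6), the solution for nearby parameters lies on its own branch (16) at this value of $u$, with $p$ close to $p_0$ and $\beta(p)>0$. By local uniqueness, it follows this branch as $u$ increases.

Let $p_1$ be the largest zero of $\beta$ below $p_0$, or $0$ if there is none. The solution cannot pass $p_1$, since $p$ is differentiable in $u$ before $u_c$. Nor can it stop earlier: the model would then be generic with $R$ analytic at $u_c$, contrary to the proof of Proposition 5. So $u_c$ is reached exactly at $p=p_1$.

If $a\ge0$, then $p_1=0$ by the signs in Proposition 9. The model is non-generic, and (15) and (17) give its phase.

If $a<0$, then $p_1>0$ and the model is generic. As we approach a dilute point, $p_1^b\sim(1-b)|a|/a'$. Substituting in (16) gives $u_c-u_0\sim b\,|a|\,p_1^{1-b}$. ∎

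In particular, the dense phase is open. The next inequality is what makes the transition unique.

**Lemma 13.** *At a dilute point, $\partial a/\partial g_k<0$ for every $k\ge3$.*

*Proof.* Choose $\kappa$ so that $\psi=\cos(2-b)z-\kappa\theta$ vanishes at $x=\infty$, and write $\psi=\sum_{k\ge1}\psi_kx^{-k}$.

We differentiate (17), with $\cos(2-b)z$ replaced by $\psi$ and $\kappa$ kept fixed. The variation of $u_0$ does not contribute, since $\psi_\infty=0$. The variation of $K_0$ contributes a multiple of $\mathcal L(C\psi')$, which vanishes by Lemma 8 because $A_{1-b}=0$. Hence
$$(2-n)\,\theta_\infty\,\partial a/\partial g_k=-\psi_k ,$$
and we must prove that $\psi_k>0$ for $k\ge3$.

The function $(x-1)\psi$ has an integrable singularity at $1$. So (18) gives, for $k\ge1$,
$$\psi_{k+1}-\psi_k=\frac{\sin\pi b}\pi\int_Ix^{k-1}(1-x)\,\Psi\,dx,\qquad\Psi=\sinh(2-b)\varphi+\kappa\sinh b\varphi.\tag{20}$$

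*First case: $C_\infty>1$.* Then $\kappa>0$, so $\Psi>0$. Summing (20) and using $|x|\le1$ gives $\psi_k\ge\psi_1$. The ratio $\cos((2-b)z)/\theta$ has positive derivative in $C$ on $C>1$. By (10), this gives $\psi_1>0$.

*Second case: $z_\infty\in[0,\pi)$.* By (11), $\kappa\le1$. Also
$$\kappa=\cos2z_\infty+\sin2z_\infty\tan bz_\infty>-3 .$$
This is clear for $z_\infty\le\pi/2$. Otherwise $\tan bz_\infty<\tan(z_\infty/2)$ gives $\kappa>2\cos z_\infty-1$. Now
$$\frac{\Psi}{\sinh(\varphi/2)}=4\cosh(\varphi/2)\cosh\big((1-b)\varphi\big)-(1-\kappa)\frac{\sinh b\varphi}{\sinh(\varphi/2)} .$$
Since $b<1/2$, this is an increasing function of $\varphi$. Its initial value $4-2b(1-\kappa)$ is positive.

Moreover, $\sinh^2(\varphi/2)$ is proportional to $(x-\gamma_-)/(1-x)$. So $(1-x)\Psi$ is the semicircle density on $I$ multiplied by a positive increasing function. Its mean is therefore at least the midpoint $S$ of $I$, which is positive. Since $x-x^{k-1}\ge x-x^2$ on $I$, formula (20) gives $\psi_k>\psi_2$ for $k\ge3$.

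Finally, $\mathcal L(\psi)=0$ reads $\psi_2=\sum g_k\psi_k$, so $\psi_2\ge\psi_2\sum g_k$. As $\sum g_k<1$ by Lemma 3, we get $\psi_2\ge0$. Hence $\psi_k>0$. ∎

We now locate the fully packed models. Let $f=\theta/\eta$, regarded as a function of $C$.

**Proposition 14.** *The equation $Cf''(C)=f'(C)$ has a unique root $C_*$ in $(-1,\infty)$. Set*
$$\alpha_c(n)=2+2C_*\,\eta'(C_*)/\eta(C_*).$$
*Then $\alpha_c>1$. The fully packed model is dense for $\alpha<\alpha_c$, dilute for $\alpha=\alpha_c$, and generic for $\alpha>\alpha_c$.*

*Proof.* We have $2f=1+\sin((1+b)z)/\sin((1-b)z)$. This function is holomorphic off $(-\infty,-1]$, continuous up to this cut, and $O(|C|^{2b})$ at infinity. Cauchy's formula gives
$$f'(C)=\frac1\pi\int_1^\infty\frac{\Im f(-s+i0)}{(C+s)^2}\,ds,\qquad\Im f(-\cosh\varphi+i0)=\frac{\sin2\pi b\,\sinh2\varphi}{4\,|\sin((1-b)(\pi+i\varphi))|^2}>0 .$$
So $f'$ is positive, decreasing and log-convex on $(-1,\infty)$, and $f''/f'\to-\infty$ at $-1$. Hence $Cf''/f'$ decreases from $+\infty$ to $0$ on $(-1,0]$, and is negative afterwards. This gives a unique root $C_*\in(-1,0)$.

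Consider a non-generic fully packed model, and put $\mu=L(1-c)$. All functions below are evaluated at $C=C_\infty$. By (10), if $\phi_\infty=0$ then $\mathcal L(\phi)=\mu\phi'+\mu^2\phi''/2$.

Take $\phi=\theta-f_\infty\eta$, for which $\mathcal L(\phi)=0$. This gives $2/\mu=-2\eta'/\eta-f''/f'$. Since $-2C_\infty/\mu=\alpha-1$, we obtain
$$\alpha=1+C\,(2\eta'/\eta+f''/f').\tag{21}$$
Next take $\phi=(C^2-C_\infty^2)\eta$. By (11),
$$\mathcal L\big(\cos(2-b)z\big)=2\mathcal L(\phi)=2\mu^2\eta\,\big(1-Cf''/f'\big).$$
As $\eta>0$, the model is dense if $C_\infty>C_*$ and dilute if $C_\infty=C_*$. The case $C_\infty<C_*$ is impossible. By (21), a dilute model must have $\alpha=\alpha_c$.

If $\alpha>1$, a non-generic model has $C_\infty\in[C_*,0)$, so (21) bounds $\alpha$. Thus the model is generic for large $\alpha$. For $\alpha=1$ it is non-generic by the example of Section 2, and dense because $C_\infty=0$. The dense and generic phases are open, so the result follows by connectedness. ∎

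We now let $h$ vary freely again.

**Theorem 15.** *Fix $n\in(0,2)$, $\alpha>0$ and $g\ne0$.*

1. *If $\alpha\ge\alpha_c(n)$, the model is generic for every $h>0$.*
2. *If $\alpha<\alpha_c(n)$, there is a unique $h_c\in(0,\infty)$ such that the model is generic for $h<h_c$, dilute for $h=h_c$, and dense for $h>h_c$.*

*In the second case, $u_c(h)$ is analytic for $h\ne h_c$. Its restriction to $[h_c,\infty)$ extends to an analytic function $u_*$ near $h_c$. As $h\uparrow h_c$, the difference $u_c(h)-u_*(h)$ is equivalent to a positive multiple of $(h_c-h)^{1/b}$.*

*Proof.* By (1), we study the normalized weights $(\lambda^{k-2}g_k)$, where $\lambda=1/((1+\alpha)h)$. We include $\lambda=0$, which is the fully packed model. By Lemma 3, large values of $\lambda$ are generic.

By Proposition 12 and Lemma 13, a dilute value of $\lambda$ has generic values immediately to its right. If it is positive, it has dense values immediately to its left.

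Since the dense and generic phases are open, a finite right endpoint of a maximal generic interval would be dilute. We have just excluded this. Hence every value to the right of a generic or dilute value is generic. Proposition 14 gives the phase at $\lambda=0$, and both cases follow.

The statements on $u_c$ follow from Propositions 5 and 12, since $da/d\lambda\ne0$ at the dilute point. ∎

**Example: triangulations with $\alpha=1$.** Here $c=0$ and $x=1+L/C$, and the only normalized weight is $g=g_3/(2h)$. For $\phi=\phi_{(1)}C+\phi_{(2)}C^2+\phi_{(3)}C^3+\cdots$,
$$\mathcal L(\phi)/L=(1-g)\phi_{(1)}+(1-2g)L\phi_{(2)}-gL^2\phi_{(3)} .$$
Put $q=\tan(\pi b/2)$, so that $q^2=(2-n)/(2+n)$. Up to constant factors,
$$C\theta'=qC-bC^2+\tfrac12(1-b^2)q\,C^3+\cdots,\qquad C^2\eta=C^2-(1-b)q\,C^3+\cdots .$$
By (11), $\mathcal L$ vanishes on both functions at the dilute point. That is,
$$(1-g)q-(1-2g)bL-\tfrac12g(1-b^2)qL^2=0,\qquad2g-1=g(1-b)qL .$$
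Eliminating $L>0$ gives $2g>1$ and $(2g-1)^2=2g(1-g)q^2$. Therefore
$$\frac{g_3}{h_c}=1+\sqrt{\frac{2-n}{6+n}} .$$

For $n=1$ we recover the known Ising value $1+1/\sqrt7$, the exponent $7/3$ and the third-order transition. For $n=1$, Proposition 14 also gives $C_*=-1/\sqrt2$ and $\alpha_c=4$.

## 6. Final comments

For $g\ne0$, the phase diagram can be summarized as follows.

| | $h<h_c$ | $h=h_c$ | $h>h_c$ |
|---|---|---|---|
| $\alpha<\alpha_c(n)$ | generic | dilute | dense |
| $\alpha\ge\alpha_c(n)$, where $h_c=\infty$ | generic | – | – |

In particular, the face weights move the transition but have no influence on whether it exists. Several questions are not settled here.

- We have used $n<2$ in Lemma 1 and in the decoupling function. At $n=2$ the exponents $1\pm b$ merge, and logarithmic corrections are expected.
- The case $\alpha=0$ is excluded. The cut may then meet both fixed points of $\iota$.
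- If loops may cross larger faces, $\iota$ is in general replaced by an algebraic correspondence. Are there still enough dual invariants to determine the phase?
- If the degrees of empty faces are unbounded, $\mathcal L$ is no longer a finite sum. Under which decay assumptions on $g$ does Theorem 15 persist?
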